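\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Sn}{S^{n-1}}
\newcommand{\mean}{\mathcal{M}}
\newcommand{\ee}{\varepsilon}
\newcommand{\ze}{\zeta}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{The covariogram and direct sums of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

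\begin{abstract}
The covariogram $g_K$ of a convex body $K\subset\R^n$ records the volumes of the
intersections of $K$ with its translates. We describe, in every dimension and with no
regularity assumption, all pairs of convex bodies with the same covariogram: up to
translations they are the pairs $K_1+K_2$ and $K_1-K_2$, with $K_1$ and $K_2$ in
complementary subspaces. In particular every $C^1$ convex body and every strictly convex
body is determined by its covariogram, up to translations and reflections, among all
convex bodies.

The proof starts from a factorization of the Fourier-Laplace transform of $1_K$ and shows
that the growth of the factors forces $K$ to split.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a convex body in $\R^n$, $n\geq2$, and let $V$ denote volume. The
\emph{covariogram} of $K$, introduced by Matheron~\cite{M75}, is the function
\[
g_K(x)=V(K\cap(K+x)),\qquad x\in\R^n.
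\]
Since $g_K=1_K\ast1_{-K}$, it carries the same information as the modulus of the Fourier
transform of $1_K$. It does not distinguish $K$ from its translates or from its
reflections (by a reflection we mean a reflection in a point). The next question goes back
to Matheron~\cite{M86}; see~\cite{B23} for a survey.

\smallskip
\textbf{Covariogram Problem.} \emph{If two convex bodies have the same covariogram, must
one be a translate or a reflection of the other?}
\smallskip

Averkov and Bianchi~\cite{AB} prove that this is so in the plane. In $\R^3$
Bianchi~\cite{B09} proves it for polytopes, and Liu, Lu, Sun and Yang~\cite{LLSY} have very
recently proved it for all convex bodies. When $n\geq4$ the answer is negative.
Bianchi~\cite{B05} observes that if $K_1$ and $K_2$ lie in complementary subspaces, then the
\emph{direct sums} $K_1+K_2$ and $K_1-K_2$ have the same covariogram, and this gives a
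counterexample when neither summand is centrally symmetric.

The positive results available for $n\geq4$ concern special classes. They cover centrally
symmetric bodies, simplicial polytopes in general position with respect to their reflection
(Goodey, Schneider and Weil~\cite{GSW}), and very smooth bodies. For the last class
Bianchi~\cite[Theorem~1.1]{B16}, building on the work of Kobayashi~\cite{Ko} on the complex
zeros of $\widehat{1_K}$, obtains a positive answer when \emph{both} bodies have positive
Gauss curvature and a boundary of class $C^{r(n)}$, where $r(n)\geq8$ grows like $n/2$. That
paper leaves open the case of $C^2$ bodies with positive curvature, as well as the
determination of a smooth body among all convex bodies. It also points out that every known
counterexample comes from a direct sum. We prove that there are no other counterexamples.

\begin{theorem}\label{main}
Let $K$ and $L$ be convex bodies in $\R^n$, $n\geq2$. Then $g_K=g_L$ if and only if there are
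complementary linear subspaces $E_1$, $E_2$ of $\R^n$ (one of which may be $\{o\}$) and compact
convex sets $K_i\subset E_i$ such that, up to translations,
\[
K=K_1+K_2\quad\text{and}\quad L=K_1-K_2 .
\]
\end{theorem}

\begin{corollary}\label{cor}
A convex body in $\R^n$ is determined by its covariogram among all convex bodies, up to
translations and reflections, if and only if it is not the direct sum of two convex sets
neither of which is centrally symmetric. In particular, every convex body with $C^1$ boundary
and every strictly convex body is determined.
\end{corollary}

This contains \cite[Theorem~1.1]{B16}. Since segments are centrally symmetric, it also
contains the solutions of the problem in dimensions two and three, which we do not use.

Let us describe the proof. If $g_K=g_L$, the Laplace transforms of $1_K$ and $1_L$ can be
written as $A(z)B(z)$ and $A(z)B(-z)$. Such factorizations are familiar in phase retrieval
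(see \cite[Section~7]{B16}). We rely on a discovery of Liu, Lu, Sun and
Yang~\cite[Section~3]{LLSY}, valid in every dimension: for real $\theta$, the function
$A(z+\theta)B(z-\theta)$ is again the transform of a function supported in $K$. They
differentiate it in $\theta$ to obtain a vector field on $K$. By studying this field in thin
boundary layers they show, when $n=3$, that the odd parts of the surface area measures of $K$
and $L$ differ by a Lipschitz factor which equals $\pm1$ on their support.

In Section~\ref{sec_fact} we recall their construction, and we deduce from the growth of $A$
and $B$ that $K=P+Q$ and $L=P-Q$ for suitable convex sets $P$ and $Q$. In
Section~\ref{sec_area} we follow their plan to compare the surface area measures in any
dimension. This settles the case $\dim Q=n$.

The main difficulty is that the linear hulls of $P$ and $Q$ may overlap, as they do already
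for some factorizations of the transform of a ball. The remaining sections deal with it. In
Section~\ref{sec_faces} we prove a relation between opposite faces of $P$, $Q$ and $K$. It
implies (Section~\ref{sec_complete}) that the sections of $L$ parallel to $Q$ are maximal
among the sets of the same diameter, for a suitable norm. In Section~\ref{sec_extreme} we show
that certain extreme sections of $K$ and $L$ have the same covariogram, and then that they
are reflections of each other. These two facts force all the sections of $L$ to be translates
of a single set, and Theorem~\ref{main} follows in Section~\ref{sec_proof}.

\section{Definitions, notation and preliminaries}

\subsection{Basic notation and convex geometry}
We write $o$ for the origin, $\Ball(x,r)$ for an open ball, and $x\cdot y$ for the scalar
product, extended bilinearly to $\C^n$. The letters $c$ and $C$ denote positive constants.
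They may depend on the objects that have been fixed, but not on running variables such as
$R$, $\la$, $\xi$ or $z$.

We refer to Schneider~\cite{Sc} for convex geometry. A \emph{convex body} is a compact convex
set with interior points. For a nonempty compact convex set $M$, $h_M$ is the support function,
$w_M(u)=h_M(u)+h_M(-u)$ is the width function and $M^u=\{x\in M:u\cdot x=h_M(u)\}$ is the face
in direction $u$. Faces are additive under Minkowski addition, and
\begin{equation}\label{face}
h_{M^u}(\eta)=\lim_{t\to0^+}\frac{h_M(u+t\eta)-h_M(u)}{t}.
\end{equation}
If $M$ is a convex body, $\sigma$ is the surface measure on $\pa M$. At $\sigma$-almost every
point (the \emph{regular} points) there is a unique outer unit normal $\nu$. The image $S_M$ of
$\sigma$ under $\nu$ is the \emph{surface area measure}, and it determines $M$ up to translations
\cite[Theorem~8.1.1]{Sc}. The integrals $\int|v\cdot u|\,d\mu(u)$, $v\in\Sn$, determine the even
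part of a signed measure $\mu$ on $\Sn$ \cite[Theorem~3.5.4]{Sc}. As $t\to0^+$,
\[
g_M(tv)=V(M)-\frac t2\int_{\Sn}|v\cdot u|\,dS_M(u)+o(t).
\]
Hence $g_M$ determines $V(M)$ and the even part of $S_M$.

\subsection{Laplace transform and log-concave measures}
For $z\in\C^n$ let $F_M(z)$ be the mean value of $e^{z\cdot x}$ on $M$, with respect to the
Lebesgue measure of the affine hull of $M$. Let now $M$ be a convex body and $\xi\in\R^n$. We
put $d_\xi(x)=h_M(\xi)-\xi\cdot x$ and denote by $\mu_\xi$ the probability measure on $M$ with
density proportional to $e^{\xi\cdot x}$. Unless otherwise stated, $d_\xi$ and $\mu_\xi$ refer to
$M=K$. We have
\begin{equation}\label{depth}
\int d_\xi\,d\mu_\xi\leq n,\qquad\int e^{d_\xi/2}\,d\mu_\xi\leq2^n .
\end{equation}
Indeed, if $o\in M^\xi$ then $t^n\int_Me^{-td_\xi}dx=\int_{tM}e^{\xi\cdot x}dx$ increases with
$t>0$. Moreover, for $y\in M$ and $\eta\in\R^n$,
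\begin{equation}\label{lower}
F_M(\xi+\eta)\geq c\,(1+|\eta|)^{-n}e^{\eta\cdot y-d_\xi(y)}F_M(\xi),
\end{equation}
with $c=e^{-\diam M}$, as one sees by integrating only on $(1-t)y+tM$ with $t=1/(1+|\eta|)$. In
particular $R^{-1}\log F_M(R\eta)\to h_M(\eta)$ as $R\to\infty$.

A log-concave probability density $f$ with barycenter $o$ and identity covariance matrix
satisfies
\begin{equation}\label{iso}
c\,1_{\Ball(o,c)}(y)\leq f(y)\leq Ce^{-c|y|},
\end{equation}
with constants depending only on the dimension. The lower bound and the bound $f\leq C$ are
in \cite[Theorem~5.14]{LV}. They imply that the convex set $\{f\geq f(o)/2\}$ has bounded
diameter, and the decay follows from log-concavity.

\subsection{Functions of one variable}
If $f$ is holomorphic and $|f|\leq1$ in the half-plane $\re\ze>0$, with zeros $\ze_j$ there, then
comparison with the Blaschke product gives
\begin{equation}\label{blaschke}
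\sum_j\frac{s\re\ze_j}{s^2+|\ze_j|^2}\leq\sum_j\log\left|\frac{s+\ze_j}{s-\ze_j}\right|
\leq-\log|f(s)|,\qquad s>0.
\end{equation}
Zeros are always counted with multiplicity. Given a sequence $R_j\to\infty$, we write
\[
\mean[f(R)]=\lim_{j\to\infty}\frac1{\log R_j}\int_1^{R_j}f(R)\,\frac{dR}R
\]
when the limit exists. If $f$ is bounded and $a>0$, then $\mean[f(aR)]=\mean[f(R)]$. If $f$ is
Lipschitz, the identity $f'-f/R=R(f/R)'$ gives
\begin{equation}\label{meander}
\mean[f'(R)]=\mean[f(R)/R].
\end{equation}

\section{Factorization and Minkowski decomposition}\label{sec_fact}
From now on $K$ and $L$ are convex bodies with $g_K=g_L$, and $V$ also denotes their common
volume. A \emph{factorization} of $(K,L)$ is a pair $(A,B)$ of entire functions of exponential
type on $\C^n$, real on $\R^n$ and equal to $1$ at $o$, such that
\[
F_K(z)=A(z)B(z),\qquad F_L(z)=A(z)B(-z).
\]
Since $F_K>0$ on $\R^n$, both factors are positive there. We put
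\[
\Phi(z,z')=A(z+z')B(z-z'),\qquad\gamma(\xi)=\log A(\xi)-\log B(\xi)\quad(\xi\in\R^n).
\]
Exchanging $K$ and $L$ amounts to replacing $B(z)$ by $B(-z)$.

The next proposition and lemma are, with minor changes, Lemmas~2.2, 3.1 and 3.2 of~\cite{LLSY}.
We reproduce the arguments of that paper for completeness.

\begin{proposition}[Liu, Lu, Sun and Yang~\cite{LLSY}]\label{prop_fact}
A factorization of $(K,L)$ exists, and every factorization has the following properties.
\begin{enumerate}[(I)]
\item For $\theta,k\in\R^n$ and $z\in\C^n$,
\begin{align*}
|\Phi(ik,\theta)|&=|F_L(\theta+ik)|,&|\Phi(z,\theta)|&\leq F_L(\theta)e^{h_K(\re z)},\\
|\Phi(\theta,ik)|&=|F_K(\theta+ik)|,&|\Phi(\theta,z)|&\leq F_K(\theta)e^{h_L(\re z)}.
\end{align*}
\item There is $X\in L^2(K;\R^n)$ such that, for all $\xi,v\in\R^n$,
\begin{gather}
\int X\,d\mu_\xi=\nabla\gamma(\xi),\qquad\int|X|^2\,d\mu_\xi\leq C,\label{Xmom}\\
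\int_KX(x)\big(1_K(x+v)+1_K(x-v)\big)\,dx=\int_Ly\,\big(1_L(y+v)+1_L(y-v)\big)\,dy.\label{Xcov}
\end{gather}
\item The functions $\log A$ and $\log B$ are Lipschitz on $\R^n$. For $\xi\in\R^n$ and $z\in\C^n$
we have $|A(\xi+z)|\leq A(\xi)e^{C|z|}$ and $|B(\xi+z)|\leq B(\xi)e^{C|z|}$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem_type}
Let $F$ be the Laplace transform of a probability measure supported in $\Ball(o,\rho)$. Let $G$ be
an entire function of order at most one which divides $F$, is real on $\R^n$, and satisfies
$G(o)=1$ and $|\nabla G(o)|\leq\rho$. Then $|G(z)|\leq e^{C\rho|z|}$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $u\in\Sn$ and let $\ze_j$ be the zeros of $G(\ze u)$. They are zeros of $F(\ze u)$, so by
Jensen's formula at most $C\rho r$ of them have modulus less than $r$. Applying
\eqref{blaschke} to $e^{-\rho\ze}F(\pm\ze u)$ and letting $s\to0$ gives
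$\sum|\re(1/\ze_j)|\leq4\rho$. The zeros are nonreal and come in conjugate pairs. In the
Hadamard product of $G(\ze u)$ a pair contributes a factor of modulus at most
$(1+|\ze/\ze_j|^2)\exp(4|\ze||\re(1/\ze_j)|)$. Hence $|G(\ze u)|\leq e^{C\rho|\ze|}$. For general $z$
apply the maximum principle to $s\mapsto G(z+s^2\bar z)$, noting that
$z+s^2\bar z=2s\re(\bar sz)$ when $|s|=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_fact}]
Since $F_K(z)F_K(-z)=F_L(z)F_L(-z)$, the map $z\mapsto-z$ exchanges the zero divisor $\Delta$ of
$F_K/F_L$ with its polar divisor. As $\Delta$ is part of the divisor of $F_K$, it has order at most
one. By the theorem of Lelong and Stoll \cite[Chapter~3]{LG}, it is the divisor of an entire
function $B$ of order at most one. Such a function is unique up to the exponential of an affine
function. We normalize it by $B(o)=1$ and $2\nabla B(o)=\nabla F_K(o)-\nabla F_L(o)$. Then $B$ is
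real on $\R^n$, because $\Delta$ is invariant under conjugation. The entire function $A=F_K/B$ has
order at most one. The functions $A(z)B(-z)$ and $F_L(z)$ have the same divisor and the same value
and gradient at $o$, so they coincide. By Lemma~\ref{lem_type}, $(A,B)$ is a factorization.

\emph{Assertion (I).} Since $B$ is real on $\R^n$,
\begin{equation}\label{swap}
|\Phi(\xi+ik,\theta)|=|\Phi(\xi,\theta+ik)|,\qquad\xi,\theta,k\in\R^n.
\end{equation}
This gives the two identities. The function $\ze\mapsto\Phi(\xi,ik+\ze\theta)$ has type at most
$C|\theta|$ and is bounded by $F_K(\xi)$ on the imaginary axis. By the Phragm\'en-Lindel\"of
principle and \eqref{swap}, $|\Phi(\xi+ik,\theta)|\leq e^{C|\theta|+h_K(\xi)}$. By the Paley-Wiener
theorem, $V\Phi(\cdot,\theta)$ is the Laplace transform of a real function $p_\theta\in L^2$ supported
in $K$. Likewise $V\Phi(\xi,\cdot)$ is the transform of a real function $q_\xi\in L^2$ supported in
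$L$. Now $\Phi(ik+\ze\xi,\theta)e^{-\ze h_K(\xi)}$ is bounded for $\re\ze\geq0$, hence bounded by its
supremum on the imaginary axis. This is the first inequality, and the second is symmetric.

\emph{Assertion (II).} Plancherel's formula and \eqref{swap} give
$\int_Ke^{\xi\cdot x}p_\theta^2=\int_Le^{2\theta\cdot y}q_{\xi/2}^2$. In particular
$\int q_{\xi/2}^2=VF_K(\xi)$, since $p_o=1_K$. Thus
$\int(p_\theta^2+p_{-\theta}^2)\,d\mu_\xi\leq2\cosh(C|\theta|)$. On the other hand
$\int p_\theta\,d\mu_\xi=\Phi(\xi,\theta)/F_K(\xi)>0$ and
\[
\Phi(\xi,\theta)\Phi(\xi,-\theta)=F_K(\xi+\theta)F_K(\xi-\theta)\geq F_K(\xi)^2,
\]
so that $\int(p_\theta+p_{-\theta})\,d\mu_\xi\geq2$. Therefore
\[
\int(p_\theta-1)^2\,d\mu_\xi\leq2\cosh(C|\theta|)-2 .
\]
As $s\to0$, the quotients $(p_{s\theta}-1_K)/s$ are bounded in $L^2(K)$ and their $\mu_\xi$-means tend
to $\theta\cdot\nabla\gamma(\xi)$. Hence they converge weakly to $\theta\cdot X$, for a field $X$
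satisfying \eqref{Xmom}. By (I), $p_{s\theta}$ and $e^{s\theta\cdot y}1_L$ have the same autocorrelation.
Differentiating this equality at $s=0$ gives \eqref{Xcov}.

\emph{Assertion (III).} Both $\nabla\gamma$ and $\nabla\log F_K$ are bounded on $\R^n$, so $\log A$ and
$\log B$ are Lipschitz. Now apply Lemma~\ref{lem_type} to $A(\xi+\cdot)/A(\xi)$ and
$B(\xi+\cdot)/B(\xi)$, which divide the Laplace transform of $\mu_\xi$.
\end{proof}

The factors need not be transforms of distributions, and $R^{-1}\log A(R\xi)$ need not converge.
After averaging in $R$, however, one can argue as in the plurisubharmonic proof of the theorem of
supports \cite[Chapter~16]{Ho}.

\begin{proposition}\label{prop_PQ}
Let $(A,B)$ be a factorization of $(K,L)$. Every sequence $R_j\to\infty$ has a subsequence for which
\[
h_P(\xi)=\mean[R^{-1}\log A(R\xi)],\qquad h_Q(\xi)=\mean[R^{-1}\log B(R\xi)]
\]
exist for all $\xi\in\R^n$ and are the support functions of compact convex sets $P$ and $Q$.
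Moreover $K=P+Q$ and $L=P-Q$.
\end{proposition}

\begin{proof}
Consider the plurisubharmonic functions
\[
U_j(z)=\frac1{\log R_j}\int_1^{R_j}\frac{\log|A(Rz)|}{R}\,\frac{dR}R .
\]
They vanish at $o$, are uniformly Lipschitz on $\R^n$ and satisfy $U_j(\xi+z)\leq U_j(\xi)+C|z|$.
Along a subsequence they converge locally uniformly on $\R^n$ to a function $h$, and in
$L^1_{\rm loc}(\C^n)$ to a plurisubharmonic function $U\geq\limsup U_j$ \cite[Theorem~4.1.9]{Ho}.
Then $U(\xi+z)\leq h(\xi)+C|z|$ and $U=h$ on $\R^n$. Also $U(\bar z)=U(z)$. The functions
$R^{-1}\log|A(Rz)|$ are bounded in $L^1_{\rm loc}$, so $U$ is positively homogeneous of degree one.
Let $U'$ be obtained from $B$ in the same way. Then $U(z)+U'(z)\leq h_K(\re z)$.

A subharmonic function on $\C$ which is positively homogeneous of degree one is convex. Hence, for
$k\in\R^n$, $2U(ik)=U(ik)+U(-ik)\geq0$. The same holds for $U'$, and therefore $U(ik)=0$. The
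function $U(ik+\ze\xi)-h(\xi)\re\ze$ grows at most linearly, vanishes on the imaginary axis, and is
at most $C|k|$ on the positive real axis. The Phragm\'en-Lindel\"of principle, applied in two
quadrants and then in the half-plane, gives $U(\xi+ik)\leq h(\xi)$. Thus, for $\xi,v\in\R^n$,
\[
h(\xi)=U(\xi)\leq\frac1{2\pi}\int_0^{2\pi}U(\xi+e^{it}v)\,dt
\leq\frac1{2\pi}\int_0^{2\pi}h(\xi+v\cos t)\,dt .
\]
Mollifying and expanding at $v=o$ shows that $h$ is convex, so it is a support function $h_P$. The
same applies to $B$. Finally $h_P(\xi)+h_Q(\xi)=h_K(\xi)$ and $h_P(\xi)+h_Q(-\xi)=h_L(\xi)$, by the
remark after \eqref{lower}.
\end{proof}

We fix $A$, $B$, $(R_j)$, $P$ and $Q$. Passing to a further subsequence does not change $P$ and $Q$.
Multiplying $A$ and $B$ by exponentials of real linear functions translates $P$ and $Q$, and hence
$K$ and $L$. We may thus assume that $o$ is in the relative interior of $P$ and of $Q$, so that it is
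interior to $K$ and to $L$.

\section{Comparison of the surface area measures}\label{sec_area}
The next result is a version in $\R^n$ of the relation obtained for $n=3$ in \cite[Section~4]{LLSY}.

\begin{proposition}\label{prop_area}
The measures $w_QS_K$ and $w_QS_{-L}$ coincide.
\end{proposition}

We shall show that $X$ has an averaged trace on $\pa K$ with normal component $h_P-h_Q$. To this end
we must pass from the means in \eqref{Xmom} to means on boundary layers.

Fix $v\in\Sn$ and let $D$ be the relative interior of the projection of $K$ on $v^\perp$. For $y\in D$
write the chord of $K$ over $y$ as $\{y+tv:\phi(y)-\ell(y)\leq t\leq\phi(y)\}$. Let $u(y)$ be a Borel
choice of an outer unit normal at $y+\phi(y)v$; it is continuous wherever $\phi$ is differentiable. For
$R>0$ let $Y_R(y)$ and $W_R(y)$ be the means of $X$ and of $|X|^2$ on the chord, with respect to the
weight $e^{Rt}$.

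\begin{lemma}\label{lem_trace}
We have $\int_DW_R\,dy\leq C$ for all $R>0$. For every continuous $\chi$ with compact support in $D$,
\[
\lim_{R\to\infty}\int_D\chi(y)\,u(y)\cdot\left(Y_R(y)-\nabla\gamma\Big(\frac{R\,u(y)}{u(y)\cdot v}\Big)\right)dy=0 .
\]
\end{lemma}

\begin{proof}
For $p\in v^\perp$ let $\rho_p$ be the projection of $\mu_{p+Rv}$ on $D$. It is log-concave, with density
proportional to $e^{p\cdot y+R\phi(y)}(1-e^{-R\ell(y)})$. By \eqref{Xmom},
\begin{equation}\label{Ymom}
\int Y_R\,d\rho_p=\nabla\gamma(p+Rv),\qquad\int|Y_R|^2\,d\rho_p\leq\int W_R\,d\rho_p\leq C .
\end{equation}

\emph{Step 1: an averaging operator.} The barycenter of $\rho_p$, as a function of $p$, is a
diffeomorphism of $v^\perp$ onto $D$, and its differential is the covariance matrix of $\rho_p$. Let $p(y)$
be the inverse map, let $\Sigma(y)$ be the covariance matrix of $\rho_{p(y)}$, and put
$|a|_y=|\Sigma(y)^{-1/2}a|$. These objects depend on $R$, but the constants below do not. The derivative
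of the covariance with respect to $p$ is the tensor of third central moments. Hence \eqref{iso} shows that
the derivative of $y\mapsto|b|_y^2$ in direction $a$ is bounded by $C|a|_y|b|_y^2$. (This is the
self-concordance inequality; compare Bubeck and Eldan~\cite{BE}.) By \eqref{iso}, for small $\ee$ the
ellipsoid $\mathcal E(y)=\{y':|y'-y|_y<\ee\}$ lies in $D$. Integrating the inequality along segments,
first with $b=a$, gives
\begin{equation}\label{slow}
|\cdot|_{y'}=(1+O(\ee))\,|\cdot|_y\qquad\text{for }y'\in\mathcal E(y).
\end{equation}
Let $T_\ee f(y)$ be the Lebesgue mean of $f$ on $\mathcal E(y)$. By \eqref{slow}, the set
$\{y:y'\in\mathcal E(y)\}$ lies between two $|\cdot|_{y'}$-balls centered at $y'$ with radii
$\ee(1+O(\ee))$. So the adjoint operator satisfies $T_\ee^*1=1+O(\ee)$. By \eqref{iso} and \eqref{Ymom},
$T_\ee W_R\leq C\ee^{1-n}$. Fixing a small $\ee$ and integrating on $D$ proves the first assertion.

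Put $\Psi=\chi u$. The ellipsoids have diameter at most $C\ee$, and $\Psi$ is bounded and continuous
almost everywhere. Hence $T^*_\ee\Psi\to\Psi$ in $L^2(D)$ as $\ee\to0$, uniformly in $R$. Since $Y_R$ is
bounded in $L^2(D)$, it suffices to prove the second assertion with $T_\ee Y_R$ in place of $Y_R$, for
each small $\ee$. By dominated convergence it is enough to prove that the new integrand tends to $0$ at
each point $y_0$ where $\phi$ is differentiable.

\emph{Step 2: the pointwise limit.} Put $u_0=u(y_0)$ and $\xi_0=u_0/(u_0\cdot v)=v-\nabla\phi(y_0)$. We
first show that
\begin{equation}\label{radial}
\xi_R/R\to\xi_0\quad\text{implies}\quad u_0\cdot\big(\nabla\gamma(\xi_R)-\nabla\gamma(R\xi_0)\big)\to0 .
\end{equation}
The second derivative of $t\mapsto\gamma(t\xi)$ is the covariance of $\xi\cdot X$ and $\xi\cdot x$ under
$\mu_{t\xi}$. For $t\geq1$ it is bounded by $C|\xi|$, by \eqref{depth} and \eqref{Xmom}. So, for $s>0$,
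$\xi\cdot\nabla\gamma(\xi)$ differs from $(\gamma(\xi+s\xi)-\gamma(\xi))/s$ by at most $Cs|\xi|$. Apply this
to $\xi_R$ and to $R\xi_0$, divide by $R$, and use that $\gamma$ is Lipschitz. Letting $R\to\infty$ and
then $s\to0$ gives \eqref{radial}.

Now use the coordinates $\tilde y=\Sigma(y_0)^{-1/2}(y-y_0)$. In them $\rho_{p(y_0)}$ has a density $f_R$
satisfying \eqref{iso}. Let $Z_R=u_0\cdot(Y_R-\nabla\gamma(R\xi_0))$. By \eqref{Ymom}, the functions
$Z_Rf_R$ are bounded in $L^2(e^{c|\tilde y|}d\tilde y)$. Fix $a\in v^\perp$ with $|a|<c/2$ and let
$p=p(y_0)+\Sigma(y_0)^{-1/2}a$. The density of $\rho_p$ is proportional to $e^{a\cdot\tilde y}f_R$, so it
is everywhere at most $C$ times its value at $y_0$. Therefore
\[
p\cdot(y-y_0)+R(\phi(y)-\phi(y_0))\leq C
\]
for $R\geq1$ and $y$ in a fixed neighborhood of $y_0$. This forces $p/R\to-\nabla\phi(y_0)$. By
\eqref{Ymom} and \eqref{radial}, $\int e^{a\cdot\tilde y}Z_Rf_R\,d\tilde y\to0$. Thus the Laplace transform
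of any weak limit of $Z_Rf_R$ vanishes near $o$, and $Z_Rf_R\to0$ weakly. On $\Ball(o,\ee)$ the functions
$1/f_R$ are uniformly bounded and equicontinuous, by \eqref{iso} and log-concavity. Hence
$\int_{\Ball(o,\ee)}Z_R\,d\tilde y\to0$, which is what we had to prove.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_area}]
Let $\delta(x)=\dist(x,\pa K)$. If $x\in K$ and $\delta(x)<t$, then one of the $2n$ points obtained by
moving $x$ by $t\sqrt n$ along a coordinate direction is outside $K$. The first assertion of
Lemma~\ref{lem_trace}, with $R=1/t$, gives
\begin{equation}\label{layer}
\int_{K\cap\{\delta<t\}}|X|^2\,dx\leq Ct,\qquad t>0 .
\end{equation}
For a regular point $x\in\pa K$ and $0<s<R\,x\cdot\nu(x)/2$ put
\[
x_{s,R}=\Big(1-\frac s{R\,x\cdot\nu(x)}\Big)x,\qquad X_R(x,s)=X(x_{s,R}),
\]
and let $X_R(x,s)=0$ for larger $s$. We have $cs\leq R\,\delta(x_{s,R})\leq s$. In the coordinates $(x,s)$
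Lebesgue measure is $R^{-1}(1-s/(R\,x\cdot\nu))^{n-1}ds\,d\sigma$. By \eqref{layer}, the fields $X_R$ are
bounded in $L^2((1+s)^{-2}ds\,d\sigma)$. After passing to a subsequence of $(R_j)$, the mean
$X^*=\mean[X_R]$ exists as a weak limit in this space. Since $X_{aR}(x,as)=X_R(x,s)$, the field $X^*$ does
not depend on $s$.

Suppose that $\chi_R$ are functions on $K$ with $|\chi_R|\leq Ce^{-cR\delta}$ and
$\chi_R(x_{s,R})\to\chi_\infty(x,s)$ almost everywhere. The Cauchy-Schwarz inequality and dominated
convergence give
\begin{equation}\label{test}
\mean\Big[R\int_K\chi_RX\,dx\Big]=\int_{\pa K}X^*(x)\int_0^\infty\chi_\infty(x,s)\,ds\,d\sigma(x).
\end{equation}
We use this twice. In both cases $\chi_\infty$ is found by noting that, at a regular point $x$, the sets
$R(K-x)$ converge to a half-space.

First take $\chi_R(y+tv)=\Psi(y)e^{R(t-\phi(y))}$, componentwise, with $\Psi=\chi u$ as above. Then
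$\chi_\infty=\Psi e^{-s/(v\cdot\nu)}$ on the graph of $\phi$, and $\chi_\infty=0$ elsewhere. So
\[
\mean\Big[\int_D\chi\,u\cdot Y_R\,dy\Big]=\int_D\chi(y)\,u(y)\cdot X^*(y+\phi(y)v)\,dy .
\]
By Lemma~\ref{lem_trace}, \eqref{meander} and Proposition~\ref{prop_PQ}, the left-hand side equals
$\int_D\chi\,(h_P-h_Q)(u)\,dy$. As $\chi$ and $v$ are arbitrary,
\begin{equation}\label{normal}
\nu\cdot X^*=(h_P-h_Q)(\nu)=(h_L-w_Q)(\nu)\qquad\sigma\text{-almost everywhere on }\pa K.
\end{equation}

Next take $\chi_R(x)=2-1_K(x+v/R)-1_K(x-v/R)$, for which $\chi_\infty$ is the characteristic function of
$\{s<|v\cdot\nu|\}$. By \eqref{test} and by \eqref{Xcov}, used at $o$ and at $v/R$,
\[
\int_{\pa K}|v\cdot\nu|\,X^*\,d\sigma=\int_{\pa L}|v\cdot\nu|\,y\,d\sigma,\qquad v\in\Sn .
\]
So the images under $\nu$ of the vector measures $X^*d\sigma$ and $y\,d\sigma$ have the same even part. We
test them against $\varphi(u)u$, with $\varphi$ odd and continuous on $\Sn$. By \eqref{normal},
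\[
\int\varphi\,w_Q\,dS_K=\int\varphi\,h_L\,d(S_K-S_L)=\frac12\int\varphi\,w_L\,d(S_K-S_L),
\]
where the last step uses that $S_K-S_L$ is odd. Exchange $K$ and $L$, which leaves $w_Q$ and $w_L=w_K$
unchanged, and add the two identities. We find that $w_Q(S_K+S_L)$ is even. Thus $w_QS_K$ and $w_QS_{-L}$
have the same odd part. They also have the same even part.
\end{proof}

\section{A relation between opposite faces}\label{sec_faces}

\begin{proposition}\label{prop_faces}
For $S_L$-almost every $u\in\Sn$ we have
\[
P^u+Q^{-u}\subset\conv(K^u\cup K^{-u}).
\]
\end{proposition}

The reason is that, on average, only the faces $K^{\pm u}$ contribute to $F_K$ at high frequencies in
direction $u$. This bounds $\Phi(\theta,\xi)/F_L(\xi)$ for suitable real $\xi$ close to $Ru$, while the
growth of this quotient in $\theta$ is governed by $P^u+Q^{-u}$.

We need three lemmas. In this section $d_\xi$ refers to $L$. In the first two lemmas $u\in\Sn$ and
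$0<\delta<1/4$ are fixed. The first is a cap covering argument, in the spirit of B\'ar\'any and
Larman~\cite{BL}; see also \cite[Lemma~4.1]{LLSY}.

\begin{lemma}\label{lem_caps}
Let $\Gamma\subset\Sn\cap\Ball(u,\delta/2)$ be a Borel set with $S_L(\Gamma)>0$. For all large $R$ there is a
compact set $\Xi_R\subset R\,\Ball(u,\delta)$ such that
\[
\int_{\Xi_R}F_L(\xi)^2e^{-2h_L(\xi)}\,d\xi\geq\frac cR ,
\]
and such that each $\xi\in\Xi_R$ satisfies $d_\xi\leq1$ on $L^v$ for some $v\in\Gamma$.
\end{lemma}

\begin{proof}
For $v\in\Gamma$ let $M_v=\{y\in L:d_{Rv}(y)\leq1\}$ and
$D_v=\{\xi:w_{M_v}(\xi-Rv)\leq\ee\}$. The cap $M_v$ contains a ball of radius $c/R$. We can thus fix
$\ee\leq1/2$, independent of $R$ and $v$, so that $D_v\subset R\,\Ball(u,\delta)$. By John's theorem,
$V(M_v)V(D_v)\geq c$.

Let $\xi\in D_v$ and $y_0\in L^v$. Contracting $y\in L$ towards $y_0$ until it enters $M_v$ shows that
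$|(\xi-Rv)\cdot(y-y_0)|\leq\ee\max\{1,d_{Rv}(y)\}$. Hence $d_\xi(y_0)\leq\ee$ and
\begin{equation}\label{compare}
\tfrac12d_{Rv}-1\leq d_\xi\leq2d_{Rv}+1\qquad\text{on }L.
\end{equation}
In particular $F_L(\xi)e^{-h_L(\xi)}\geq cV(M_v)$, and the integral in the statement, taken on $D_v$, is at
least $cV(M_v)$.

Choose a maximal family of pairwise disjoint sets $D_{v_i}$, and let $\Xi_R$ be their union. The family is
finite, because $V(D_v)\geq c$. Each $D_v$ meets some $D_{v_i}$, and then \eqref{compare} gives
$M_v\subset\{y\in L:d_{Rv_i}(y)\leq8\}$. The last set has volume at most $8^nV(M_{v_i})$. Finally, the union of
the caps $M_v$ contains all points $ty$ with $y\in\pa L$, $\nu(y)\in\Gamma$ and
$1-1/(R\diam L)\leq t\leq1$. These points fill a volume at least $c/R$. So $\sum_iV(M_{v_i})\geq c/R$.
\end{proof}

\begin{lemma}\label{lem_energy}
There is a constant $C$ such that, for every $\theta\in\R^n$,
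\[
\limsup_{R\to\infty}\,R\int_{R\,\Ball(u,\delta)}\Phi(\theta,\xi)^2e^{-2h_L(\xi)}\,d\xi\leq Ce^{2m(\theta)},
\]
where $m(\theta)=\sup\{\theta\cdot x:x\in K^v\cup K^{-v},\ v\in\Ball(u,2\delta)\}$.
\end{lemma}

\begin{proof}
For $v\in\Sn$ the function $\Phi(\theta,\ze v)e^{-\ze h_L(v)}\ze^n/(\ze+R)^n$ is bounded and holomorphic for
$\re\ze>0$, by Proposition~\ref{prop_fact}(I). Its squared modulus is dominated by its Poisson integral.
Hence, for $R/2\leq r\leq2R$,
\[
\Phi(\theta,rv)^2e^{-2rh_L(v)}\leq C\int_\R|F_K(\theta+itv)|^2\frac{R\,t^{2n}}{(R^2+t^2)^{n+1}}\,dt .
\]
Let $\Lambda_\delta$ be the union of the lines through $o$ that meet $\Ball(u,\delta)$. Integrating in polar
coordinates, we bound the integral in the statement by
\begin{equation}\label{cone}
C\int_{\Lambda_\delta}|F_K(\theta+ik)|^2\min\{1,|k|^2/R^2\}\,dk .
\end{equation}
Choose an even smooth function $\chi\geq0$, with compact support in $\Lambda_{2\delta}\setminus\{o\}$, which
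equals $1$ on $\Lambda_\delta\cap\{1\leq|k|\leq2\}$. Put
\[
a(r)=r\int_{\R^n}\chi(k/r)|F_K(\theta+ik)|^2\,dk .
\]
Then $R$ times \eqref{cone} is at most $C\sum_{j\in\mathbb Z}2^{-|j|}a(2^jR)$. It suffices to show that $a$ is
bounded and that $\lim_{r\to\infty}a(r)\leq Ce^{2m(\theta)}$.

Let $f=e^{\theta\cdot x}1_K$ and $N(y)=\int|f(x+y)-f(x)|^2dx$. Then $N(y)/|y|$ is bounded and
$rN(y/r)\to\int_{\pa K}|y\cdot\nu|e^{2\theta\cdot x}d\sigma$. Let $\psi$ be the inverse Fourier transform of
$\chi$; it has integral $0$. By Plancherel's formula
\[
a(r)=-\frac{(2\pi)^n}{2V^2}\int\psi(y)\,rN(y/r)\,dy
\longrightarrow-\frac{(2\pi)^n}{2V^2}\int_{\pa K}e^{2\theta\cdot x}\int\psi(y)|y\cdot\nu|\,dy\,d\sigma ,
\]
and $a$ is bounded. If $\nu\notin\Lambda_{2\delta}$, then $\chi$ vanishes on the line $\R\nu$. In that case $\psi$
has integral $0$ on every hyperplane orthogonal to $\nu$, and the inner integral vanishes. At the remaining
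points of $\pa K$ we have $\theta\cdot x\leq m(\theta)$.
\end{proof}

The last lemma replaces the monotonicity of the difference quotients of a convex function.

\begin{lemma}\label{lem_slit}
Let $f$ be subharmonic on $\C$. Assume $f(\ze)\leq b|\ze|$ on $\C$, $f\leq0$ on $i\R$, and $|f(t)|\leq bt$ for
$t>0$. Then, for $0<s<S/2$,
\[
\frac{f(s)}s\leq\frac2\pi\int_0^{\pi/2}\frac{f(S/\cos\alpha)}{S/\cos\alpha}\,d\alpha+Cb\,\frac{s^2}{S^2},
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The function $f(Sw/\sqrt{1+w^2})$ is subharmonic for $\re w>0$. It is bounded above except near $\pm i$,
where it grows at most like $|w\mp i|^{-1/2}$. So it is dominated by the Poisson integral of its boundary
values. These are nonpositive between $-i$ and $i$, and equal $f(S/\cos\alpha)$ at $w=\pm i/\sin\alpha$. At
$w=s/\sqrt{S^2-s^2}$ we obtain
\[
f(s)\leq\frac2\pi\int_0^{\pi/2}f(S/\cos\alpha)\,\frac{w\cos\alpha}{1+w^2\sin^2\alpha}\,d\alpha ,
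\]
and the assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_faces}]
It suffices to compare the support functions of the two sets at a fixed $\eta\in\Sn$. For $S_L$-almost every
$u$, the point $(u,w_{L^u}(\eta))$ belongs to the support of the image of $S_L$ under the Borel map
$v\mapsto(v,w_{L^v}(\eta))$. Fix such a $u$ and put $l=\max\{h_{K^u}(\eta),h_{K^{-u}}(\eta)\}$.

Let $\ee>0$. Faces depend upper semicontinuously on the direction, so we can choose
$\delta<\min\{\ee,1/4\}$ such that $m(\eta)\leq l+\ee$ in Lemma~\ref{lem_energy}. The set
\[
\Gamma=\{v\in\Sn\cap\Ball(u,\delta/2):w_{L^v}(\eta)>w_{L^u}(\eta)-\ee\}
\]
has positive $S_L$-measure. Let $s>0$. By Lemmas~\ref{lem_caps} and~\ref{lem_energy}, for every large $R$
there is $\xi_R\in\Xi_R$ with
\[
\Phi(s\eta,\xi_R)\leq C_\ee\,e^{s(l+\ee)}F_L(\xi_R),
\]
where $C_\ee$ does not depend on $s$ or $R$. By \eqref{lower} and the last property of $\Xi_R$,
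\begin{align*}
\Phi(s\eta,\xi_R)\Phi(-s\eta,\xi_R)&=F_L(\xi_R+s\eta)F_L(\xi_R-s\eta)\\
&\geq c\,(1+s)^{-2n}e^{s(w_{L^u}(\eta)-\ee)}F_L(\xi_R)^2 .
\end{align*}
So the function $f_R(\ze)=\log|\Phi(-\ze\eta,\xi_R)/F_L(\xi_R)|$ satisfies, with a new constant $C_\ee$,
\begin{equation}\label{flower}
\frac{f_R(s)}s\geq w_{L^u}(\eta)-l-2\ee-\frac{C_\ee+2n\log(1+s)}s .
\end{equation}

By Proposition~\ref{prop_fact}, (I) and (III), Lemma~\ref{lem_slit} applies to $f_R$ with $b$ independent of
$R$. We use it with $S=\kappa R$, for a fixed $\kappa>0$. Since $|\xi_R-Ru|\leq\ee R$ and $\log A$, $\log B$ are
Lipschitz, for $t\geq\kappa$ we have
\[
\frac{f_R(tR)}{tR}\leq\frac1{tR}\log\frac{A(R(u-t\eta))\,B(R(-u-t\eta))}{A(Ru)\,B(-Ru)}+\frac{C\ee}\kappa ,
\]
with $C$ depending only on $A$ and $B$. The first term on the right is bounded, uniformly in $t$ and $R$, and
its mean is
\[
q(t)=\frac{h_P(u-t\eta)-h_P(u)}t+\frac{h_Q(-u-t\eta)-h_Q(-u)}t .
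\]
Taking means, we conclude that the right-hand side of \eqref{flower} is at most
\[
\frac2\pi\int_0^{\pi/2}q(\kappa/\cos\alpha)\,d\alpha+\frac{C\ee}\kappa .
\]
Let $s\to\infty$, then $\ee\to0$, and then $\kappa\to0$. By \eqref{face},
\[
w_{L^u}(\eta)-l\leq h_{P^u+Q^{-u}}(-\eta).
\]
The sets $L^u=P^u-Q^{-u}$ and $P^u+Q^{-u}$ have the same width function. Therefore
$h_{P^u+Q^{-u}}(\eta)\leq l$.
\end{proof}

\section{The sections parallel to $Q$}\label{sec_complete}
In this section and the next, $E$ is the linear hull of $Q$ and we assume $0<\dim E<n$. Let $\Pi$ be the
orthogonal projection on $E^\perp$, and let $T=\Pi P=\Pi K=\Pi L$. For $x\in T$ put $P(x)=(P-x)\cap E$, and
define $K(x)$ and $L(x)$ in the same way. Then
\[
K(x)=P(x)+Q,\qquad L(x)=P(x)-Q,
\]
and these two sets are convex bodies in $E$. Let $\|\cdot\|$ be the norm with unit ball $L-L$. In this
section distances and diameters refer to this norm. Each $L(x)$ has diameter at most $1$.

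\begin{proposition}\label{prop_complete}
The following assertions hold.
\begin{enumerate}[(I)]
\item For each $x\in T$ and each $p$ in the relative boundary of $L(x)$ there is $p'\in L(x)$ with
$\|p-p'\|=1$.
\item For each $x\in T$, no subset of $E$ of diameter at most $1$ properly contains $L(x)$.
\item The maps $x\mapsto L(x)$ and $x\mapsto K(x)$ are Lipschitz on $T$ for the Hausdorff distance.
\end{enumerate}
\end{proposition}

Sets with property (II) are called \emph{complete}; see Eggleston~\cite{Eg}.

\begin{proof}
Let $u\notin E^\perp$ satisfy the inclusion of Proposition~\ref{prop_faces}, and put
$t=w_Q(u)/w_K(u)\in(0,1]$. The set $P^u+Q^{-u}$ lies in the hyperplane $\{y:u\cdot y=h_K(u)-w_Q(u)\}$, so it is
contained in $(1-t)K^u+tK^{-u}$. Applying $\Pi$ gives $\Pi P^u\subset(1-t)\Pi P^u+t\,\Pi P^{-u}$. By the
cancellation law $\Pi P^u\subset\Pi P^{-u}$, that is, $\Pi L^u\subset\Pi L^{-u}$. Hence for each $p\in L^u$ there
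is $p'\in L^{-u}$ with $p-p'\in E$, and clearly $\|p-p'\|=1$.

Consider the points of $\pa L$ that project into the relative interior of $T$. They form a relatively open
subset of $\pa L$, and their normals are not in $E^\perp$. By what we have just proved, $\sigma$-almost every
such point $p$ has a partner $p'\in L$ with $p-p'\in E$ and $\|p-p'\|=1$. By compactness all of them do. This is
(I) for $x$ interior to $T$.

Let $x$ be interior to $T$. Since $L(x)$ contains a translate of $-Q$, it contains a ball of $E$ with some
center $a$ and with radius $\varrho>0$ independent of $x$. Given $q\in E\setminus L(x)$, let $p$ be the relative
boundary point of $L(x)$ on the segment $[a,q]$, and let $p'$ be as in (I). Write $q-p=t(p-a)$, so that
$t\geq\dist(q,L(x))$. We have $\|a-p'\|\leq1-\varrho$ and $(1+t)(p-p')=(q-p')+t(a-p')$. Therefore
\begin{equation}\label{complete}
\max_{p'\in L(x)}\|q-p'\|\geq1+\varrho\dist(q,L(x)),\qquad q\in E\setminus L(x).
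\end{equation}

For $x,x_1\in T$ and $0<t<1$ put $x_t=(1-t)x+tx_1$. By convexity $L(x_t)\supset(1-t)L(x)+tL(x_1)$, so each
point of $L(x)$ is within $Ct$ of $L(x_t)$. Consequently $\|q-p'\|\leq1+Ct$ for $q\in L(x_t)$ and $p'\in L(x)$. If
$x$ is interior, \eqref{complete} now shows that the Hausdorff distance between $L(x)$ and $L(x_t)$ is at most
$Ct$. Choose $r>0$ with $\Ball(o,r)\cap E^\perp\subset T$. If $x$ and $x'$ are distinct interior points and
$t=|x-x'|/r<1$, then $(1-t)x'=(1-t)x+tx_1$ for some $x_1\in T$. Both $L(x)$ and $L(x')$ are thus within $Ct$ of
$L((1-t)x')$. So $L(x)$ is Lipschitz in the interior of $T$.

For any $x\in T$ we have $L((1-t)x)\to L(x)$ as $t\to0^+$, because $L$ is closed and convex. Hence the
Lipschitz estimate, \eqref{complete} and (I) extend to all $x\in T$. Assertion (II) follows from
\eqref{complete}. Finally $h_{K(x)}-h_{L(x)}$ does not depend on $x$, so $K(x)$ is Lipschitz too.
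\end{proof}

\section{Symmetry of the extreme sections}\label{sec_extreme}
We call $x_0\in T$ a \emph{farthest point} if it maximizes on $T$ the Euclidean distance from some point of
$E^\perp$.

\begin{proposition}\label{prop_sym}
If $x_0$ is a farthest point of $T$, then $P(x_0)$ is centrally symmetric.
\end{proposition}

This is obvious if $\dim E=1$, so we assume $\dim E\geq2$. We shall apply Proposition~\ref{prop_area}, in the
space $E$, to $K(x_0)$ and $L(x_0)$. We must check that these bodies have the same covariogram, and that the
factor they inherit from $B$ keeps enough zeros.

There is a unit vector $u\in E^\perp$ such that $|x-x_0|^2\leq C\,u\cdot(x_0-x)$ on $T$. Thus $K^u=x_0+K(x_0)$ and
$L^u=x_0+L(x_0)$. By \eqref{depth}, $\int|\Pi y-x_0|\,d\mu_{\la u}(y)\leq C\la^{-1/2}$ for $\la>0$. Conditionally on
$\Pi y=x$, the measure $\mu_{\la u}$ is uniform on $x+K(x)$. The volume of $K(x)$ in $E$ is bounded below. By
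Proposition~\ref{prop_complete}(III), the symmetric difference of $K(x)$ and $K(x_0)$ has volume at most
$C|x-x_0|$. It follows that
\begin{equation}\label{rate}
\left|\frac{F_K(\la u+z)}{F_K(\la u)}-F_{K^u}(z)\right|\leq C\la^{-1/2}(1+|z|)\,e^{h_K(\re z)},
\qquad\la>0,\ z\in\C^n .
\end{equation}
The same holds for $L$.

The continuous function $u\cdot\nabla\log B(Ru)-u\cdot\nabla\log B(-Ru)$ has mean $w_Q(u)=0$, by
\eqref{meander}. So it tends to $0$ along some sequence $\la_j\to\infty$. By Proposition~\ref{prop_fact}(III)
and Montel's theorem we may assume that, locally uniformly in $\C^n$,
\[
\frac{A(\la_ju+z)}{A(\la_ju)}\to A_+(z),\qquad\frac{B(\pm\la_ju+z)}{B(\pm\la_ju)}\to B_\pm(z).
\]
The limits have exponential type, are real on $\R^n$ and equal $1$ at $o$. By \eqref{rate},
\begin{equation}\label{limfact}
F_{K^u}(z)=A_+(z)B_+(z),\qquad F_{L^u}(z)=A_+(z)B_-(-z).
\end{equation}
Let $G$ be one of $A_+$, $B_+$, $B_-$, and let $v\in E^\perp$. Then
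\begin{equation}\label{expo}
G(z+\ze v)=G(z)\,e^{\ze\,v\cdot\nabla G(o)},\qquad z\in\C^n,\ \ze\in\C .
\end{equation}
Indeed, if $F_{K^u}(z)F_{L^u}(-z)\neq0$, then $\ze\mapsto G(z+\ze v)$ has no zeros, by \eqref{limfact}. So it
equals $G(z)e^{a(z)\ze}$, where $|a(z)|$ is bounded in terms of the type of $G$. The function $a$ is bounded and
holomorphic outside an analytic hypersurface, and therefore constant.

\begin{lemma}\label{lem_hom}
The bodies $K(x_0)$ and $L(x_0)$ have the same covariogram in $E$. The restrictions of $A_+$ and $B_+$ to
$E+iE$ form a factorization of $(K(x_0),L(x_0))$.
\end{lemma}

\begin{proof}
The function $G=A_+B_-$ is the limit of $\Phi(\cdot,\la_ju)/F_L(\la_ju)$, so $|G(z)|\leq e^{h_K(\re z)}$. By the
choice of $\la_j$ we have $u\cdot\nabla G(o)=u\cdot\nabla F_{K^u}(o)=h_K(u)$. Using \eqref{expo} and \eqref{face},
\[
|G(z)|=|G(z+\la u)|\,e^{-\la h_K(u)}\leq e^{h_K(\la u+\re z)-\la h_K(u)}\longrightarrow e^{h_{K^u}(\re z)}
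\]
as $\la\to\infty$. Moreover $|G(ik)|=|F_{L(x_0)}(ik)|$ for $k\in E$. Let $V_E$ denote volume in $E$. By the
theorems of Paley-Wiener and Plancherel, the restriction of $G$ to $E+iE$ is the Laplace transform of a function
$f$ supported in $K(x_0)$, with
\[
\int_Ef=1,\qquad\int_E|f|^2=\frac1{V_E(L(x_0))}.
\]
The Cauchy-Schwarz inequality gives $V_E(L(x_0))\leq V_E(K(x_0))$. Exchanging $K$ and $L$ gives the opposite
inequality. So equality holds in the Cauchy-Schwarz inequality, and $f$ is constant on $K(x_0)$. Therefore
$A_+B_-=A_+B_+$, and $B_-=B_+$, on $E+iE$. The lemma follows from \eqref{limfact} and the equality of the
volumes.
\end{proof}

After passing to a subsequence of $(R_j)$, Proposition~\ref{prop_PQ} associates a compact convex set
$Q'\subset E$ with the factor $B_+$.

\begin{lemma}\label{lem_drift}
Let $\eta\in\R^n\setminus\{o\}$ satisfy $w_{K^u}(\eta)=w_K(\eta)$. Then $w_Q(\eta)\leq4\,w_{Q'}(\eta)$.
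\end{lemma}

\begin{proof}
We follow the zeros $\ze_j$ of $b_\la(\ze)=B(\la u+\ze\eta)/B(\la u)$ as $\la$ goes from $1$ to $\infty$, where
$b_\infty(\ze)=B_+(\ze\eta)$. For $R\geq2$ put
\[
\beta(\la,R)=\frac{b_\la'(R)}{b_\la(R)}-\frac{b_\la'(-R)}{b_\la(-R)}=\sum_j\frac{2R}{R^2-\ze_j^2},
\qquad\beta^*(\la,R)=\sum_j\frac{2R}{R^2+|\ze_j|^2}.
\]
The series for $\beta$ comes from Hadamard's theorem. By \eqref{meander}, the Lipschitz continuity of $\log B$,
and \eqref{expo},
\begin{equation}\label{ends}
\mean[\beta(1,R)]=w_Q(\eta),\qquad\mean[\beta(\infty,R)]=w_{Q'}(\eta).
\end{equation}
Put $\la_R=e^{\sqrt R}$.

\emph{Step 1: the range $1\leq\la\leq\la_R$.} Let $\mathcal S=\{\ze:2n|\im\ze|<\re\ze\}$ and
\[
I_\pm(\la,\ze)=\int_Ke^{-\la d_u(x)-\ze d_{\pm\eta}(x)}\,dx .
\]
This is $F_K(\la u\pm\ze\eta)$ times a nonvanishing factor. By hypothesis $K^u$ meets both $K^\eta$ and
$K^{-\eta}$, so $d_{su\pm t\eta}=s\,d_u+t\,d_{\pm\eta}$ for $s,t\geq0$. From \eqref{depth} and the inequality
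$|e^{it}-1|\leq|t|$ we get
\[
|I_\pm(\la,\ze)|\geq\tfrac12I_\pm(\re\la,\re\ze),\qquad\la\in\mathcal S,\ \ze\in\mathcal S\cup\{0\}.
\]
From \eqref{lower}, with $y\in K^u\cap K^{\pm\eta}$, we get $I_\pm(\re\la,R)\geq cR^{-n}I_\pm(\re\la,0)$. Also
$|I_\pm(\la,\ze)|\leq I_\pm(\re\la,0)$ when $\re\ze\geq0$. Hence, for $\la\in\mathcal S$, the zeros $\ze_j$ lie outside
$\pm\mathcal S$, and \eqref{blaschke} gives
\[
\sum_j\frac{R\,|\re\ze_j|}{R^2+|\ze_j|^2}\leq C\log R .
\]
By Hurwitz's theorem both facts hold for $\la=\infty$ too. For $\ze\notin\pm\mathcal S$ we have
$|R^2-\ze^2|\geq c(R^2+|\ze|^2)$, and so
\[
\left|\frac{2R}{R^2-\ze^2}-\frac{2R}{R^2+|\ze|^2}\right|
=\frac{4R\,|\ze|\,|\re\ze|}{|R^2-\ze^2|\,(R^2+|\ze|^2)}\leq\frac{C|\re\ze|}{R^2+|\ze|^2}.
\]
Therefore
\begin{equation}\label{real}
|\beta(\la,R)-\beta^*(\la,R)|\leq C\,\frac{\log R}R,\qquad\la\in\mathcal S\cup\{\infty\}.
\end{equation}
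Since $\beta^*$ is real, \eqref{real} bounds the imaginary part of the holomorphic function $\beta(\cdot,R)$ on
$\mathcal S$. The gradient estimate for harmonic functions gives $|\pa_\la\beta(\la,R)|\leq C(\log R)/(\la R)$ for
$\la>0$. Thus
\begin{equation}\label{first}
|\beta(\la_R,R)-\beta(1,R)|\leq C\,\frac{\log R}{\sqrt R}.
\end{equation}

\emph{Step 2: the range $\la\geq\la_R$.} Let $N_\la(r)$ be the number of zeros of $b_\la$ with $|\ze|\leq r$. We
claim that, for large $R$,
\begin{equation}\label{count}
N_{\la_R}(r)\leq N_\infty(2r),\qquad0<r\leq R^2 .
\end{equation}
For $\re\ze\geq0$ let $\psi(\ze)$ be the product of the two functions $F_{K^u}(\pm\ze\eta)e^{-\ze h_K(\pm\eta)}$. Each
of them has modulus at most $1$. Put $\ee_R=e^{-\sqrt R/4}$. By \eqref{rate}, fo large $R$,
\begin{equation}\label{nozero}
b_\la(\pm\ze)\neq0\quad\text{if}\quad\la_R\leq\la\leq\infty,\ \ \re\ze\geq0,\ \ |\ze|\leq2R^2,\ \ |\psi(\ze)|>\ee_R .
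\end{equation}
The lower bounds of Step~1 give $\psi(3r/2)\geq cR^{-4n}$. Let $\Omega$ be the component containing $3r/2$ of the
set
\[
\{\ze:\ r<|\ze|<2r,\ \re\ze>0,\ |\psi(\ze)|>\ee_R\}.
\]
In the half-annulus, let $\omega$ be the harm onic measure of the two vertical sides. Its value at $3r/2$ is a
positive number independent of $r$. If $|\psi|\leq\ee_R$ at all points of $\pa\Omega$ outside the two circles, then
$\log|\psi|\leq\omega\log\ee_R$ in $\Omega$, by the maximum principle. For large $R$ this contradicts the lower bound
for $\psi(3r/2)$. Hence $\Omega$ reaches the imaginary axis at a point where $r<|\ze|<2r$ and $|\psi|>\ee_R$.

Since $|\psi(\bar\ze)|=|\psi(\ze)|$, there is a simple arc in the first quadrant that joins the two axes, and on
which $r<|\ze|<2r$ and $|\psi|>\ee_R$. Reflecting it in the axes we obtain a Jordan curve separating the two
circles. By \eqref{nozero}, no $b_\la$ with $\la_R\leq\la\leq\infty$ vanishes on this curve. By the argument
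principle, the number of zeros it encloses is constant for $\la_R\leq\la<\infty$. It is the same for $\la=\infty$,
because $b_{\la_j}\to b_\infty$. This proves \eqref{count}.

By Jensen's formula $N_{\la_R}(r)\leq Cr$ for all $r$. So \eqref{count} gives
\[
\beta^*(\la_R,R)=\int_0^\infty\frac{4Rr\,N_{\la_R}(r)}{(R^2+r^2)^2}\,dr
\leq\int_0^\infty\frac{4Rr\,N_\infty(2r)}{(R^2+r^2)^2}\,dr+\frac CR\leq4\beta^*(\infty,R)+\frac CR .
\]
Together with \eqref{real} and \eqref{first}, this shows that $\beta(1,R)\leq4\beta(\infty,R)+o(1)$ as $R\to\infty$.
The lemma follows from \eqref{ends}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_sym}]
Let $p$ be a regular boundary point of $L(x_0)$ in $E$, with outer unit normal $v\in E$. Let $p'$ be as in
Proposition~\ref{prop_complete}(I), and let $\eta$ be an outer normal to $L-L$ at $p-p'$. Then
$\eta\cdot(p-p')=w_L(\eta)>0$. Hence $x_0+p\in L^\eta$, and the projection of $\eta$ on $E$ is a positive multiple
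of $v$. Moreover
\[
w_{K^u}(\eta)=w_{L^u}(\eta)=w_L(\eta)=w_K(\eta).
\]
Since $Q$ spans $E$ we have $w_Q(\eta)>0$, and Lemma~\ref{lem_drift} gives $w_{Q'}(v)>0$.

Thus the symmetric set $\{w_{Q'}=0\}$ is null for $S_{L(x_0)}$, the surface area measures being now taken in $E$.
It is then null for $S_{-L(x_0)}$ and for $S_{K(x_0)}$ too, because by Lemma~\ref{lem_hom} the three measures have
the same even part. By Proposition~\ref{prop_area}, $w_{Q'}S_{K(x_0)}=w_{Q'}S_{-L(x_0)}$. Therefore
$S_{K(x_0)}=S_{-L(x_0)}$, and $P(x_0)+Q$ is a translate of $-P(x_0)+Q$. Cancelling $Q$ completes the proof.
\end{proof}

\section{The Covariogram Problem for arbitrary convex bodies}\label{sec_proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The covariogram of a direct sum is a constant multiple of the product of the covariograms of the summands, with
a constant depending only on $E_1$ and $E_2$. So the condition is sufficient.

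Conversely, let $g_K=g_L$. Write $K=P+Q$ and $L=P-Q$ as in Section~\ref{sec_fact}, and let $E$ be the linear hull of
$Q$. If $E=\{o\}$ then $K=L$. If $E=\R^n$ then $w_Q>0$ on $\Sn$, so $S_K=S_{-L}$ by Proposition~\ref{prop_area}, and $L$
is a translate of $-K$. Assume now $0<\dim E<n$.

Let $x_0$ and $x_1$ be farthest points of $T$. By Proposition~\ref{prop_sym}, $P(x_i)$ is a translate of a set
$Z_i=-Z_i$. Put $Z=\conv(Z_0\cup Z_1)$. Then
\[
w_{Z-Q}=\max\{w_{Z_0-Q},\,w_{Z_1-Q}\}\leq w_L ,
\]
so $Z-Q$ has diameter at most $1$ for the norm $\|\cdot\|$. It contains $Z_i-Q$, which is a translate of $L(x_i)$. By
Proposition~\ref{prop_complete}(II), $Z_0=Z=Z_1$. Hence $P(x)$ is a translate of one fixed set $Z=-Z$ for every
farthest point $x$.

The set $K_1=\{p\in\R^n:p+Z\subset P\}$ is compact and convex, and $\Pi K_1$ contains all farthest points. The closed
convex hull of these points is $T$, because for each unit vector $v\in E^\perp$ the points of $T$ farthest from $-tv$
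accumulate on $T^v$ as $t\to\infty$. So $\Pi K_1=T$. If $p\in K_1$ and $x=\Pi p$, then $L(x)\supset(p-x)+Z-Q$. The
set on the right is complete and $L(x)$ has diameter at most $1$, so equality holds, and $P(x)=(p-x)+Z$.

It follows that $P=K_1+Z$ and that $\Pi$ maps $K_1$ bijectively onto $T$. Since $K_1$ is convex, its affine hull is a
translate of a subspace $E_1$ complementary to $E$. With $E_2=E$ and $K_2=Z+Q$ we obtain
\[
K=K_1+K_2,\qquad L=K_1+Z-Q=K_1-K_2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By the cancellation law, $K_1-K_2$ is a translate of $K_1+K_2$ exactly when $K_2$ is centrally symmetric. It is a
translate of $-(K_1+K_2)$ exactly when $K_1$ is centrally symmetric. The first assertion thus follows from
Theorem~\ref{main}. If both summands of a direct sum have positive dimension, its boundary contains segments, and
the sum of a relative boundary point of $K_1$ and one of $K_2$ has two independent normals. Such a body is neither
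strictly convex nor of class $C^1$.
\end{proof}

\begin{remark}
The convexity of both bodies is used throughout. Theorem~\ref{main} says nothing on the determination of a convex
body among nonconvex sets, nor on the cross covariogram problem studied in \cite[Section~6]{B16}.
\end{remark}

\end{document}
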